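\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mainthm}{Main Theorem}

\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cA}{\mathcal A}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}
\title[The Bombieri--Lang conjecture in positive characteristic]{A counterexample to the geometric Bombieri--Lang conjecture in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{2020 {\it Mathematics Subject Classification}: Primary 14G05; Secondary 11G35, 14G17, 11U05}

\begin{abstract}
We disprove the Bombieri--Lang conjecture over function fields, as formulated by Gillet and R\"ossler, in every positive characteristic. The counterexample is a surface of general type over $\F_p(t)$ that has Zariski dense rational points and is not dominated by any constant variety, even inseparably. Its canonical model is a tame cyclic cover of a product of curves of genus at least two, so it contains no rational or elliptic curve. We show that the singular points of this cover cannot be avoided. We also prove that, for $p\ge 7$, no algorithm decides whether a variety of general type over $\F_p(t)$ has dense rational points.
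\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $k$ be an algebraically closed field and let $L$ be the function field of a positive-dimensional variety over $k$. A variety over an extension of $k$ is {\it constant} if it is the base change of a variety over $k$. A variety over $L$ is {\it isotrivial} if it becomes constant over $\overline L$. A constant variety has a dense set of $L$-points, and so does every variety that it dominates over $L$. For varieties of general type, this is expected to be the only reason for density. Gillet and R\"ossler \cite[Conjecture 1.1]{GR} state this folklore conjecture, in all characteristics, as follows.

\medskip
\noindent{\bf The geometric Bombieri--Lang conjecture}. {\it Let $V$ be a variety of general type over $L$ such that $V(L)$ is Zariski dense. Then there exist a variety $Z$ over $k$ and a dominant, generically finite rational map $Z_{L^{\rm sep}}\dashrightarrow V_{L^{\rm sep}}$.}
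\medskip

In characteristic $p$, the conjecture is known for curves by Samuel \cite{Sa} and for subvarieties of abelian varieties by Hrushovski \cite{Hr}. When $L$ has transcendence degree one, it is also known for subvarieties of smooth projective varieties with ample cotangent bundle \cite{GR}. In characteristic zero, Xie--Yuan \cite{XY1,XY2} and Gao \cite{Gao} proved it for all varieties that admit a finite morphism to an abelian variety.

It has long been known that more naive statements fail in characteristic $p$. Shioda \cite{Sh} found unirational surfaces of general type, and Gasbarri \cite{Gas} constructed non-isotrivial surfaces of general type with dense rational points; see also \cite{AV}. These surfaces are images of constant ones under inseparable maps, which the conjecture allows. Our main result shows that the conjecture itself is false, and that it fails for a variety that is finite over an abelian variety.

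Throughout the paper, $p$ is a prime, $K=\F_p(t)$, and
\[
d=2\quad\text{if $p$ is odd},\qquad d=3\quad\text{if $p=2$}.
\]
Thus $d$ divides $p+1$.

\begin{mainthm}
For every $p$, there is a smooth projective geometrically connected minimal surface $S$ of general type over $K$ with the following properties.
\begin{itemize}
\item[\rm (i)] The set $S(K)$ is Zariski dense.
\item[\rm (ii)] Let $k\subset\Omega$ be algebraically closed fields with $K\subset \Omega$ and $t\notin k$. Then no variety $Z$ over $k$ admits a dominant rational map $Z_\Omega\dashrightarrow S_\Omega$.
\item[\rm (iii)] The canonical model $X$ of $S$ is a cyclic cover of degree $d$ of a product of two smooth curves of genus $2d-2$. In particular, $X$ admits a finite morphism to an abelian variety, and the only curves of geometric genus at most one on $S_{\overline K}$ are the finitely many curves contracted in $X$.
\item[\rm (iv)] The Kodaira--Spencer class of $S$ is nonzero. The Chern numbers $(c_1^2,c_2)$ are $(64,56)$ if $p$ is odd and $(864,648)$ if $p=2$.
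\end{itemize}
\end{mainthm}

The surface is explicit. For odd $p$, let $f_1,f_2\in\F_p[T]$ be distinct monic irreducible polynomials of degree six. Then $S$ is the minimal model of
\begin{equation}\label{eq:intro}
u^2=f_1(t)f_1(x),\qquad v^2=f_2(t)f_2(z),\qquad y^2=tz(x-t)(z-x),
\end{equation}
and a dense set of points is given by $x=t^q$, $z=t^{q^2}$, where $q$ runs over powers of $p$.

\begin{corollary}\label{cor:all}
The geometric Bombieri--Lang conjecture fails over every function field $L$ of positive characteristic, in every dimension at least two.
\end{corollary}

\noindent{\bf Remarks}.
\begin{enumerate}
\item Every rational map from an abelian variety to $X_{\overline K}$ is constant. Hence the conjecture is not repaired by removing Lang's special set, or by assuming that this set is empty.
\item Hrushovski's theorem does not extend from subvarieties of abelian varieties to their tame covers. Likewise, the theorem of Xie--Yuan and Gao fails in characteristic $p$, even if its conclusion is weakened to domination by a constant variety.
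\item By Samuel's theorem, the dimension in Corollary \ref{cor:all} is optimal.
\end{enumerate}

The surface $X$ has finitely many rational double points; for odd $p$ these are twelve nodes. The next theorem shows that singularities are needed in any tame Galois cover of this kind.

\begin{theorem}\label{thm:smooth}
Let $L$ be a global function field of characteristic $p$, and let $Y$ be a product of smooth projective geometrically connected curves of genus at least two over $L$. Let $\pi:X\to Y$ be a finite Galois cover of degree prime to $p$, with $X$ smooth and geometrically connected. If $X(L)$ is Zariski dense, then $X_{\overline L}$ is the base change of a variety over $\overline\F_p$.
\end{theorem}

One may ask for another description of the varieties of general type with dense rational points. It turns out that this problem is as hard as the same problem for all smooth projective varieties.

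\begin{theorem}\label{thm:universal}
Let $L$ be an infinite field of characteristic $p$, and let $V$ be a smooth projective geometrically connected variety of dimension $n\ge1$ over $L$. There exist a smooth projective geometrically connected variety $W$ of general type and dimension $2n$, and a surjective morphism $W\to V$, with the following property. For every extension $L'/L$, the set $W(L')$ is Zariski dense if and only if $V(L')$ is Zariski dense.
\end{theorem}

Combining this with results of Pheidas \cite{Ph1} and Eisentr\"ager \cite{Ei}, we rule out any computable criterion for density over $\F_p(t)$.

\begin{theorem}\label{thm:undecidable}
Let $p\ge7$. No algorithm decides, given a smooth projective geometrically connected variety $W$ of general type over $K=\F_p(t)$, whether $W(K)$ is Zariski dense.
\end{theorem}

Section \ref{sec:motivation} explains the construction on a double plane. Section \ref{sec:prelim} contains two geometric lemmas, and Section \ref{sec:main} proves the Main Theorem and its corollary. Theorem \ref{thm:smooth} is proved in Section \ref{sec:smooth}, and Theorems \ref{thm:universal} and \ref{thm:undecidable} in Section \ref{sec:undecidable}.

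\section{Motivation through a double plane}\label{sec:motivation}

Suppose in this section that $p$ is odd, and let $q$ be a power of $p$. For $f\in\F_p[T]$, the product $f(t)f(t^q)=f(t)^{q+1}$ is a square. So the curve $u^2=f(t)f(x)$ has a point with $x=t^q$ for every $q$. This use of quadratic twists goes back to Tate and Shafarevich \cite{TS}. It produces isotrivial curves, because the factor $f(t)$ does not affect the branch locus.

We apply the same identity to a polynomial $g\in\F_p[T_0,T_1]$, evaluated at two overlapping pairs:
\begin{equation}\label{eq:identity}
g(t,t^q)\,g(t^q,t^{q^2})=g(t,t^q)^{q+1}.
\end{equation}
Hence the double plane $y^2=g(t,x)g(x,z)$ has a $K$-point above $(x,z)=(t^q,t^{q^2})$. Now the factor $g(t,x)$ does affect the branch locus, and it moves with $t$. Moreover, these points are dense in the plane.

\begin{lemma}\label{lem:kronecker}
For any prime $p$ and any infinite set of powers $q$ of $p$, the points $(t^q,t^{q^2})$ are Zariski dense in $\A^2_K$.
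\end{lemma}

\begin{proof}
Let $H\in\F_p[T_0,T_1,T_2]$ be nonzero. If $q>\deg H$, then distinct monomials of $H$ become distinct powers of $t$ in $H(t,t^q,t^{q^2})$. So this value is nonzero.
\end{proof}

For $g=T_1-T_0$ we obtain the cone $y^2=(x-t)(z-x)$, from which $t$ can be removed by a translation. To prevent such changes of coordinates, we pull the cover back to a product of curves of genus at least two. We twist these curves as above so that the points survive, and this leads to \eqref{eq:intro}.

The example also shows why the usual ramification argument does not apply. A section that lifts to a smooth double cover is tangent to the branch divisor wherever it meets it. Our section meets the moving component $x=t$ transversally, at the $q$ zeros of $t^q-t$. But at each of these zeros it also meets the fixed component $z=x$, with odd multiplicity $q$. Thus it passes through a singular point of the cover.

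\section{Cyclic covers and a rigidity lemma}\label{sec:prelim}

Both lemmas of this section are standard. We include proofs because we work over imperfect fields and with inseparable maps.

\subsection{Cyclic covers}

\begin{lemma}\label{lem:cyclic}
Let $Y$ be a smooth projective geometrically connected variety over a field of characteristic $p$, let $M$ be a line bundle on $Y$, and let $\Phi\in H^0(Y,M^{d})$. Assume that the divisor of $\Phi$ is a nonempty sum of smooth divisors, any two of which meet transversally and no three of which meet. Let $X$ be defined by $y^d=\Phi$ in the total space of $M$.

Then $X$ is geometrically integral and geometrically normal. Its blow-up $S$ along the reduced singular locus is smooth, and $\omega_S$ is the pullback of $\omega_Y\otimes M^{d-1}$.
\end{lemma}

\begin{proof}
Since $p\nmid d$, the hypersurface $X$ is smooth except above the crossings. Near a crossing it has an equation $y^d=\xi\eta$, where $\xi,\eta$ are part of a system of \'etale coordinates on $Y$. So the singular locus is the smooth subscheme $y=\xi=\eta=0$. It has codimension two, hence $X$ is geometrically normal. Eisenstein's criterion along a component of the divisor of $\Phi$ shows that $X$ is geometrically integral.

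The three charts of the blow-up have equations
\[
y^{d-2}=\xi'\eta',\qquad y'^{\,d}\xi^{d-2}=\eta',\qquad y'^{\,d}\eta^{d-2}=\xi'.
\]
They are smooth for $d\in\{2,3\}$. By adjunction, $\omega_X$ is the pullback of $\omega_Y\otimes M^{d-1}$. The centre has codimension three in the total space of $M$, and $X$ has multiplicity two along it. By adjunction again, $\omega_S$ is the pullback of $\omega_X$.
\end{proof}

\subsection{Maps to curves of genus at least two}

\begin{lemma}\label{lem:rigid}
Let $Z$ and $C$ be smooth projective geometrically connected varieties over a field $k$, where $C$ is a curve of genus at least two.
\begin{itemize}
\item[\rm (a)] If $\psi:Z\to C$ is a surjective morphism, then $H^0(Z,\psi^*T_C)=0$.
\item[\rm (b)] If $k\subset\Omega$ are algebraically closed, then every dominant rational map $\psi:Z_\Omega\dashrightarrow C_\Omega$ is a morphism defined over $k$.
\end{itemize}
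\end{lemma}

\begin{proof}
(a) We have $h^0(Z,\psi^*\omega_C)\ge h^0(C,\omega_C)\ge2$. A nonzero section of $\psi^*T_C$ would embed $H^0(Z,\psi^*\omega_C)$ in the one-dimensional space $H^0(Z,\cO_Z)$.

(b) Embed $C$ in its Jacobian. A rational map from a smooth variety to an abelian variety is a morphism, so $\psi$ is a morphism. The scheme $\Hom_k(Z,C)$ is locally of finite type over $k$. The tangent space of $\Hom_k(Z,C)_\Omega$ at $\psi$ is $H^0(Z_\Omega,\psi^*T_C)$, which vanishes by (a). Hence $\psi$ is an isolated point. As $k$ is algebraically closed, every irreducible component of $\Hom_k(Z,C)_\Omega$ comes from $k$. So $\psi$ is a $k$-point.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

\subsection{Construction of the surface}
Choose distinct monic irreducible polynomials $f_1,f_2\in\F_p[T]$ of degree six. Put
\[
(a,b)=(1,\,T)\quad\text{if $p$ is odd},\qquad (a,b)=(T,\,T^2+T+1)\quad\text{if $p=2$}.
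\]
Then $\deg a=d-2$, $\deg b=d-1$, and $f_1f_2ab$ has no multiple root.

Let $C_i$ be the smooth projective curve $w^d=f_i(T)$ over $\F_p$. Since $d$ divides six, the map $T:C_i\to\PP^1$ is branched exactly at the roots of $f_i$. By the Riemann--Hurwitz formula, $C_i$ has genus $2d-2$. Consider the twists over $K$
\[
C_1':\ u^d=f_1(t)f_1(x),\qquad C_2':\ v^d=f_2(t)^{d-1}f_2(z).
\]
Over $K^{\rm sep}$ we identify $C_i'$ with $C_i$ by rescaling $u$ and $v$. Under this identification, the functions $x$ and $z$ are defined over $\F_p$.

Let $Y=C_1'\times C_2'$, let $\rho=(x,z):Y\to\PP^1\times\PP^1$, and let $M=\rho^*\cO(1,1)$. The polynomial
\begin{equation}\label{eq:Phi}
\Phi=c\,(x-t)(z-x)\,a(x)\,b(z),\qquad c=a(t)b(t)^{d-1},
\end{equation}
has bidegree $(d,d)$, so it defines a section of $M^d$.

We check the hypothesis of Lemma \ref{lem:cyclic} over $\overline K$. The divisor of $\Phi$ on $\PP^1\times\PP^1$ consists of the diagonal, the lines $x=\alpha$ with $(\alpha-t)a(\alpha)=0$, and the lines $z=\beta$ with $b(\beta)=0$. All the $\alpha$ and $\beta$ are distinct, and none is a root of $f_1f_2$. Hence the only crossings are the points $(\alpha,\alpha)$, $(\beta,\beta)$ and $(\alpha,\beta)$. They are transversal double points, and $\rho$ is \'etale above them. The preimage of each line is a disjoint union of copies of $C_1'$ or $C_2'$. The preimage of the diagonal is $C_1'\times_{\PP^1}C_2'$, which is smooth because $f_1$ and $f_2$ have no common root.

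Let $\pi:X\to Y$ be the cover $y^d=\Phi$, and let $S\to X$ be the resolution given by Lemma \ref{lem:cyclic}.

\subsection{Verification of the properties}

\begin{proof}[Proof of the Main Theorem]
We begin with (iii). The bundle $\omega_Y\otimes M^{d-1}$ is ample and $\pi$ is finite. By Lemma \ref{lem:cyclic}, the surface $S$ is minimal of general type, with canonical model $X$. The curves $C_i'$ admit finite morphisms to their Jacobians, so $X$ admits a finite morphism to an abelian variety. A curve of geometric genus at most one on $S_{\overline K}$ maps to a point of $Y$, and is therefore contracted in $X$.

Next we prove (i). Let $q=p^m$ with $m$ odd. Then $q\equiv-1\pmod d$, so $d$ divides both $q+1$ and $q^2+d-1$. For $x=t^q$ and $z=t^{q^2}$, we have
\begin{align*}
f_1(t)f_1(x)&=f_1(t)^{q+1},\\
f_2(t)^{d-1}f_2(z)&=f_2(t)^{q^2+d-1},\\
\Phi(x,z)&=(t^q-t)^{q+1}\,a(t)^{q+1}\,b(t)^{q^2+d-1}.
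\end{align*}
All three are nonzero $d$-th powers in $K$. So there is a smooth $K$-point of $X$ above $(t^q,t^{q^2})$, and it lifts to $S$. Since $X$ is irreducible and finite over $\PP^1\times\PP^1$, these points are dense by Lemma \ref{lem:kronecker}.

To prove (ii), suppose that $Z_\Omega\dashrightarrow S_\Omega$ is dominant. By de Jong's theorem \cite{dJ}, every variety over $k$ is dominated by a smooth projective one. So we may assume that $Z$ is smooth and projective. We regard $x,y,z$ as elements of $\Omega(Z)$. Lemma \ref{lem:rigid}(b), applied to the maps to $C_1$ and $C_2$, shows that $x,z\in k(Z)$. Therefore
\begin{equation}\label{eq:power}
y^d=c\,(x-t)\,h,\qquad h:=(z-x)a(x)b(z)\in k(Z)^*.
\end{equation}
Since $x\notin k$, we can write $x=\xi^{p^e}$, where $\xi\in k(Z)$ has nonzero differential. Choose a dense open set $U\subset Z$ on which $h$ is a unit and $\xi$ defines a smooth morphism $U\to\A^1_k$. The image of this morphism omits only finitely many $k$-points. As $\tau:=t^{1/p^e}$ does not lie in $k$, the fibre $\xi=\tau$ is a nonempty smooth divisor on $U_\Omega$. We have $x-t=(\xi-\tau)^{p^e}$. So the right side of \eqref{eq:power} has order $p^e$ along each component of this fibre. This is impossible, because $d\nmid p^e$.

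It remains to prove (iv). The Kodaira--Spencer class is the obstruction to extending $\partial/\partial t$ to a derivation of $\cO_S$. Suppose that such an extension $\delta$ exists, and extend scalars to $K^{\rm sep}$. Let $\delta_0$ be the derivation of $\cO_Y$ that extends $\partial/\partial t$ and kills the functions on $C_1\times C_2$ defined over $\F_p$. If $\sigma:S\to Y$ is the projection, then $\delta\circ\sigma^*-\sigma^*\circ\delta_0$ is a global section of $\sigma^*T_Y$. It vanishes by Lemma \ref{lem:rigid}(a). Hence $\delta x=\delta z=0$, and the logarithmic derivative of $y^d=\Phi$ gives
\[
d\cdot\frac{\delta y}{y}=\frac{\delta c}{c}-\frac1{x-t}.
\]
Along a ramification curve above $x=t$, the function $y$ has order one and $x-t$ has order $d$. So $\delta y$ has order $1-d<0$ there, which is a contradiction.

Finally, $M$ and $\omega_Y\otimes M^{d-1}$ are exterior products of line bundles on the two curves. Their degrees on each curve are $d$ and $d^2+3d-6$, respectively. Also $\pi_*\cO_X=\bigoplus_{i=0}^{d-1}M^{-i}$, and the singularities of $X$ are rational. Thus
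\[
c_1^2=2d\,(d^2+3d-6)^2,\qquad \chi(\cO_S)=\sum_{i=0}^{d-1}(2d-3+id)^2.
\]
These numbers are $64$ and $10$ for $d=2$, and $864$ and $126$ for $d=3$. Noether's formula $c_2=12\chi-c_1^2$ completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:all}]
Choose $t\in L\setminus k$, so that $K\subset L$. For $n\ge2$, let $V=(S\times (C_1')^{n-2})_L$. This variety is of general type. Its $L$-points are dense, by (i) and because $C_1'(K)$ is infinite. It dominates $S_L$, so by (ii) no constant variety dominates $V_{\overline L}$.
\end{proof}

\section{Smooth Galois covers}\label{sec:smooth}

We show that a generic section meets a moving divisor somewhere with multiplicity a power of $p$. To do so, we bound the multiple zeros of a function by its common zeros with its derivatives. This device was used by Corvaja and Zannier \cite{CZ}, and it is developed for tori in \cite{GNSW} and \cite{RW}. In our setting the bound for the common zeros is elementary, because the coordinates have very different degrees.

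\begin{proposition}\label{prop:mult}
Let $B=C_0,C_1,\dots,C_n$ be smooth projective connected curves over an algebraically closed field of characteristic $p$. Put $Y=C_1\times\dots\times C_n$. Consider a sequence of morphisms $\gamma=(\gamma_0,\dots,\gamma_n):B\to B\times Y$, with $\gamma_0$ the identity and all $\gamma_i$ nonconstant. Assume that:
\begin{itemize}
\item[\rm (a)] each proper closed subset of $B\times Y$ contains $\gamma(B)$ for only finitely many terms of the sequence;
\item[\rm (b)] for $i\ge1$, both $\deg\gamma_i/\deg\gamma_{i-1}$ and the inseparable degree of $\gamma_i$ tend to infinity.
\end{itemize}
Let $\cD\subset B\times Y$ be a prime divisor that dominates both $B$ and $Y$, and let $\Sigma\subset B$ be finite. Then, for all but finitely many terms, the divisor $\gamma^*\cD$ has a point outside $\Sigma$ whose multiplicity is a power of $p$ (possibly $1$).
\end{proposition}

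\begin{proof}
Put $T_j=C_0\times\dots\times C_j$. Let $j$ be the least index such that $\cD$ is a pullback from $T_j$. Then $j\ge1$, and after dropping the later factors we may assume that $j=n$. So $\cD$ has positive degree on the fibres of $T_n\to T_{n-1}$.

Let $A_i$ be the pullback of a point of $C_i$, and let $h=\deg\gamma_n$. The divisor $2\cD-A_n$ is ample relative to $T_{n-1}$. Hence $2\cD-A_n+N\sum_{i<n}A_i$ is ample for some $N$, and (b) gives
\begin{equation}\label{eq:lower}
\deg\gamma^*\cD\ge h/2-o(h).
\end{equation}

Let $Q$ be the inseparable degree of the generically finite map $\cD\to Y$. It is a power of $p$. Let $F$ be a local equation of $\cD$, and let $\partial^{(i)}$ be the Hasse derivatives with respect to a local parameter on $B$. The ideal $(F,\partial^{(1)}F,\dots,\partial^{(Q)}F)$ does not depend on these choices, so it defines a closed subscheme $Z\subset\cD$. The geometric generic fibre of $B\times Y\to Y$ meets $\cD$ with multiplicity exactly $Q$ at every intersection point. Therefore $\partial^{(i)}F$ vanishes on $\cD$ for $i<Q$, and $Z$ has codimension at least two in $T_n$.

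It follows that $Z$ does not dominate $T_{n-1}$. So $Z$ is a subscheme of the pullback $E$ of some effective divisor on $T_{n-1}$. By (a), we may assume that $\gamma(B)$ lies neither in $E$ nor in $\cD$. Then
\begin{equation}\label{eq:gcd}
\deg\gamma^*Z\le\deg\gamma^*E=O\Big(\sum_{i<n}\deg\gamma_i\Big)=o(h).
\end{equation}

By (b), we may also assume that functions on $Y$ pull back to $pQ$-th powers on $B$. These are killed by $\partial^{(i)}$ for $1\le i\le Q$. Hence
\[
\partial^{(i)}(\gamma^*F)=\gamma^*(\partial^{(i)}F)\qquad(0\le i\le Q).
\]
For $v\in B$, let $\mu_v$ and $\nu_v$ be the multiplicities of $v$ in $\gamma^*\cD$ and $\gamma^*Z$. The displayed identity shows that $\mu_v\le\nu_v+Q$. It also shows that $\mu_v=Q$ whenever $\mu_v>0$ and $\nu_v=0$.

Suppose that $\mu_v\ne Q$ for every $v\notin\Sigma$. Then $\mu_v\le(Q+1)\nu_v$ for all such $v$, and so
\[
\deg\gamma^*\cD\le (Q+1)\deg\gamma^*Z+Q\,|\Sigma|.
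\]
By \eqref{eq:lower} and \eqref{eq:gcd}, this holds for only finitely many terms.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
Every factor of $Y$ has infinitely many $L$-points. By Samuel's theorem \cite{Sa}, it becomes isomorphic over $\overline L$ to a curve defined over $k:=\overline\F_p$. The hypotheses are stable under finite extensions of $L$. So we may assume that $L=\F_q(B)$ with $B$ geometrically connected, and that $Y$ is the base change of a product $Y_0=C_1\times\dots\times C_n$ over $\F_q$.

Let $\Fr$ be the $q$-power Frobenius. A nonconstant point of $C_i(L)$ has the form $\Fr^m\circ a_i$, where $a_i:B\to C_i$ has inseparable degree less than $q$. The degrees of such maps $a_i$ are bounded by the Riemann--Hurwitz formula, so only finitely many are defined over $\F_q$. There are also only finitely many constant points. Hence there are fixed nonconstant maps $a_1,\dots,a_n$ such that the points of $X(L)$ lying above points of the form
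\[
(\Fr^{m_1}\circ a_1,\dots,\Fr^{m_n}\circ a_n)
\]
are dense. From now on we extend constants to $k$. The field $k(B)$ is countable, so we can choose a sequence of these points that has only finitely many terms in each proper closed subset of $X$.

After passing to a subsequence and renumbering, we have $m_1\le\dots\le m_n$. Fixing $m_1$ confines the points to a proper closed subset. So does fixing $r=m_i-m_{i-1}$, since two of the coordinates then lie on the image of $(a_{i-1},\Fr^r\circ a_i)$. Therefore $m_1$ and all the differences $m_i-m_{i-1}$ tend to infinity. The corresponding sections $\gamma:B\to B\times Y_0$ thus satisfy (a) and (b) of Proposition \ref{prop:mult}.

Let $D$ be a component of the branch divisor of $\pi$, and let $\cD$ be its closure in $B\times Y_0$. Since $\pi$ is Galois of degree prime to $p$, we have $\pi^*D=eR$ with $e>1$ and $p\nmid e$. Since $X$ is smooth, the divisor $R$ is Cartier. Outside a finite set $\Sigma\subset B$, the cover extends to a finite cover of $(B\setminus\Sigma)\times Y_0$ on which this equality of Cartier divisors still holds. Our sections lift to that cover. So every multiplicity of $\gamma^*\cD$ outside $\Sigma$ is divisible by $e$. By Proposition \ref{prop:mult}, the divisor $\cD$ does not dominate $Y_0$. In other words, $D$ is defined over $k$.

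By purity of the branch locus, $\pi$ is \'etale over $U_{\overline L}$ for some dense open set $U\subset Y_{0,k}$. The maximal prime-to-$p$ quotient of the fundamental group of a variety does not change under extension of algebraically closed fields \cite{Or}. Hence this \'etale cover comes from a cover $U'\to U$ over $k$. The normal variety $X_{\overline L}$ is then the base change of the normalization of $Y_{0,k}$ in $U'$.
\end{proof}

\section{Arbitrary varieties and undecidability}\label{sec:undecidable}

\subsection{Reduction to varieties of general type}

\begin{proof}[Proof of Theorem \ref{thm:universal}]
Let $A$ be a very ample line bundle on $V$. Choose an integer $m>n+1$, prime to $p$, such that $\omega_V\otimes A^{m}$ is ample. Put $F=z_0^{dm}+\dots+z_n^{dm}$. This form defines a smooth hypersurface in $\PP^n$.

Consider tuples $s\in H^0(V,A)^{n+1}$. At a given geometric point $w$ of $V$, the first-order jet of $s$ can be prescribed freely. The condition $s(w)=0$ has codimension $n+1$. So does the condition that $s(w)\ne0$ and $F(s)$ vanishes at $w$ together with its differential. Since $\dim V=n$ and $L$ is infinite, some $s$ defined over $L$ avoids both conditions at every point. It defines a finite surjective morphism $\varphi:V\to\PP^n$, and the divisor of $F(s)$ is smooth.

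Let $W$ be the resolution, given by Lemma \ref{lem:cyclic}, of the cover
\[
y^d=F(s(w))\,F(z)
\]
of $V\times\PP^n$. By the choice of $m$, it is of general type. It surjects onto $V$, so the density of $W(L')$ implies that of $V(L')$.

Conversely, assume that $V(L')$ is dense. Let $q$ be an odd power of $p$, and let $\Fr_q:\PP^n\to\PP^n$ raise the coordinates to the $q$-th power. At $z=\Fr_q(\varphi(w))$, the right side of the equation is $F(s(w))^{q+1}$, which is a $d$-th power. So the closure of the image of $W(L')$ in $V\times\PP^n$ contains the graph of $\Fr_q\circ\varphi$. The finite map $\varphi\times{\rm id}$ sends this graph onto the graph of $\Fr_q$. The latter graphs have dense union, because a nonzero polynomial $H$ in $2n$ variables satisfies $H(w_1,\dots,w_n,w_1^q,\dots,w_n^q)\ne0$ for $q>\deg H$. Hence $W(L')$ is dense.
\end{proof}

\subsection{Frobenius equivalence}
For the rest of the paper, let $p\ge7$ and let $K_\infty$ be the perfect closure of $K$. For $u,v\in K_\infty$, write $u\sim v$ if $u,v\notin\F_p$ and $v=u^{p^e}$ for some $e\in\mathbb Z$. Diophantine definitions of this relation go back to Pheidas \cite{Ph2}, and definitions by square values appear in the work of Pasten \cite{Pa}. We need the following form.

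\begin{lemma}\label{lem:link}
Let $u,v\in K_\infty$.
\begin{itemize}
\item[\rm (a)] We have $u\sim v$ if and only if $(u-a)(v-a)$ is a nonzero square in $K_\infty$ for every $a\in\F_p$. If $u\sim v$ and $u,v\in K$, then these products are squares in $K$.
\item[\rm (b)] If $u\sim v$, $tu\sim tv$ and $(t+1)u\sim(t+1)v$, then $u=v$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) If $v=u^q$ with $q\ge1$ a power of $p$, then the product is $(u-a)^{q+1}$. By symmetry, this proves one implication and the last assertion.

For the converse, note that $u,v\notin\F_p$. After raising to a power of $p$, we may assume that $u$, $v$ and the square roots lie in $K$. Replacing $u$ by a $p$-th root in $K$ does not change the square class of $u-a$, and similarly for $v$. So we may assume that $u$ and $v$ are separable maps $\PP^1\to\PP^1$, with $h=\deg u\ge\deg v$.

There are $ph$ geometric points $P$ with $u(P)\in\F_p$, counted with multiplicity. By the Riemann--Hurwitz formula, the ramified ones contribute at most $2(2h-2)$. At each of the others, the function $v-u(P)$ has odd order, so $v(P)$ is $u(P)$ or $\infty$. As $v$ has at most $h$ poles, $u-v$ has at least $(p-5)h+4>2h$ zeros. Therefore $u=v$.

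(b) Write $v=u^Q$ and $tv=(tu)^{Q'}$ with $Q,Q'\in p^{\mathbb Z}$. Then $u^{Q-Q'}=t^{Q'-1}$. If $Q\ne1$, this forces $Q'\ne Q$, so the zeros and poles of $u$ lie in $\{0,\infty\}$. In the same way they lie in $\{-1,\infty\}$. Then $u$ is constant, which is a contradiction.
\end{proof}

\begin{lemma}\label{lem:special}
Let $b_1,\dots,b_r\in K_\infty$ be linearly independent over $\F_p$, and let $c_1,\dots,c_r\in K$ be not all zero. Then $\sum c_ib_i^q\neq0$ for all large powers $q$ of $p$.
\end{lemma}

\begin{proof}
We may assume that $b_i\in K$, so that $b_i^q=b_i(t^q)$. The function $\sum c_ib_i(T)\in K(T)$ is nonzero, because $K$ and $\F_p(T)$ are linearly disjoint over $\F_p$. It therefore has finitely many zeros.
\end{proof}

\subsection{Encoding equations in a cover of affine space}
The solutions of a system of equations need not be dense in any variety that we can name in advance. We therefore split the system into equations with two inputs, and we raise each equation to its own power of Frobenius. To make the inputs generic, we write the auxiliary unknowns as sums of shares. This is the masking method of cryptography (compare \cite{ISW}).

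A subset of $K_\infty^n$ is {\it Diophantine} if it is a projection of the set of $K_\infty$-solutions of a finite system of polynomial equations over $K_\infty$.

\begin{proposition}\label{prop:encode}
Given a system that defines a Diophantine set $\cA\subset K_\infty^n$, one can compute an integer $J$ and nonzero polynomials $g_1,\dots,g_R$ over $K$ in the variables $x=(x_1,\dots,x_n)$ and $(s_j,u_j,v_j)_{1\le j\le J}$, with the following properties. Let $U$ be defined by
\[
y_l^2=g_l,\qquad g_l\neq0\qquad(1\le l\le R).
\]
\begin{itemize}
\item[\rm (a)] Each $g_l$ is a product of two factors. Each factor lies in some $\F_p[s_j,u_j,v_j]$, or has degree at most one and lies in some $K[x_i]$.
\item[\rm (b)] At every point of $U(K)$ we have $x\in\cA$.
\item[\rm (c)] If $\cA\cap K^n$ is Zariski dense in $\A^n$, then $U(K)$ has dense image in $\A^{n+3J}$.
\end{itemize}
\end{proposition}

\begin{proof}
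{\it Step 1: splitting the system.} Raising the equations to a power of $p$ and clearing denominators, we may assume that their coefficients lie in $\F_p[t]$. Adding auxiliary unknowns, we may assume that they have degree at most two. Replace each auxiliary unknown by a sum of three new unknowns, its {\it shares}. We call the $x_i$, the shares, and one further unknown $r_0$ {\it basic}.

Each equation now reads $\sum_{i=1}^m c_i(t)M_i=0$, where the $M_i$ are monomials of degree at most two in the basic unknowns. Replace it by the cycle of equations
\[
\mu_i=\mu_{i-1}+c_i(t)M_i\qquad(i\in\mathbb Z/m\mathbb Z),
\]
with new unknowns $\mu_i$. Then replace each $M_i$ of degree two by a new unknown, and add the equation saying that this unknown equals $M_i$. The new system still defines $\cA$. Its equations have the form
\begin{equation}\label{eq:gate}
w_j''=P_j(t,w_j,w_j')\qquad(1\le j\le J),
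\end{equation}
where $P_j$ is a nonconstant polynomial over $\F_p$ and $w_j,w_j',w_j''$ are unknowns. If $P_j$ involves only one unknown, we take $w_j'=r_0$. The pair $(w_j,w_j')$ is of one of two types:
\begin{itemize}
\item[(I)] two distinct basic unknowns;
\item[(II)] some $\mu_i$, and an unknown equal to a monomial of degree one or two in the basic unknowns.
\end{itemize}

{\it Step 2: the polynomials $g_l$.} For $1\le j\le J$, block $j$ has three {\it entries} $u_j$, $v_j$ and $P_j(s_j,u_j,v_j)$. We label them by the unknowns $w_j$, $w_j'$ and $w_j''$. Block $0$ has the entries $x_1,\dots,x_n$, labelled by themselves, and we put $s_0=t$.

The following pairs are called {\it links}. First, $(s_j,s_0)$ is a link for each $j\ge1$. Second, if an entry $\lambda$ of block $i$ and an entry $\lambda'$ of block $j$ have the same label, then
\[
(\lambda,\lambda'),\qquad(s_i\lambda,\ s_j\lambda'),\qquad((s_i+1)\lambda,\ (s_j+1)\lambda')
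\]
are links. Let the $g_l$ be the products $(\alpha-a)(\beta-a)$, where $(\alpha,\beta)$ is a link and $a\in\F_p$. Then (a) holds.

{\it Step 3: proof of (b).} At a point of $U(K)$, Lemma \ref{lem:link}(a) gives $\alpha\sim\beta$ for every link. In particular, $s_j=t^{q_j}$ for some power $q_j$ of $p$, with $q_0=1$. To an entry $\lambda$ of block $j$ we assign the value $\lambda^{1/q_j}\in K_\infty$. By Lemma \ref{lem:link}(b), entries with the same label receive the same value. These values satisfy \eqref{eq:gate}, because $P_j$ has coefficients in $\F_p$. Hence $x\in\cA$.

{\it Step 4: proof of (c).} Let $H$ be a nonzero polynomial on $\A^{n+3J}_K$, which we may assume to be divisible by every $g_l$. We must find a point of $U(K)$ where $H\ne0$. Let $N\ge1$ bound the degree of $H$.

There are finitely many polynomials of degree at most $2N$ over $\F_p$ in $n+1$ variables. So we can choose $x\in\cA\cap K^n$ such that no nonzero one vanishes at $(t,x)$, and such that $H(x,\cdot)\ne0$. Fix values in $K_\infty$ of the auxiliary unknowns that witness $x\in\cA$. We may then choose freely $r_0$, two shares of each auxiliary unknown, and $\mu_0$ in each cycle. This gives a family of solutions of \eqref{eq:gate} that is polynomial in the free parameters.

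We claim that $G(t,w_j,w_j')$ does not vanish identically on this family, for any $j$ and any nonzero $G$ over $\F_p$ of degree at most $N$. Any two of the shares and $r_0$ are algebraically independent on the family. Together with the choice of $x$, this proves the claim for type (I). For type (II), the unknown $w_j$ is a free parameter $\mu_0$ plus a polynomial in the basic unknowns. So it is enough to see that $(t,w_j')$ satisfies no nonzero relation over $\F_p$ of degree at most $N$. If $w_j'$ is a monomial in $x$, this follows from the choice of $x$. Otherwise $w_j'$ is nonconstant on the family. The claim follows.

As $K_\infty$ is infinite, there is a single solution at which all these finitely many values are nonzero. For this solution and each $j$, the monomials of degree at most $N$ in $(t,w_j,w_j')$ are linearly independent over $\F_p$. For $j=1,\dots,J$ in turn, substitute
\[
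(s_j,u_j,v_j)=\big(t^{q_j},\,w_j^{q_j},\,(w_j')^{q_j}\big),
\]
where $q_j$ is a large power of $p$. These values lie in $K$. By Lemma \ref{lem:special}, the polynomial $H(x,\cdot)$ remains nonzero after each substitution. We arrive at a $K$-point where $H\ne0$, and hence where every $g_l\ne0$. At this point $\alpha\sim\beta$ for every link. By Lemma \ref{lem:link}(a), it lifts to $U(K)$.
\end{proof}

\begin{lemma}\label{lem:resolve}
Each connected component of $U$ is birational to a smooth projective variety over $K$.
\end{lemma}

\begin{proof}
Call a reduced divisor on a smooth $K$-variety {\it good} if all nonempty intersections of its components are smooth over $K$ and of the expected codimension. We use embedded resolution of surfaces \cite{CJS}: a reduced surface in a smooth projective threefold over a perfect field can be turned into a strict normal crossing divisor by blowing up smooth centres.

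Apply this over $\F_p$, for each block $j\ge1$, to the union in $\PP^3$ of the plane at infinity and the zero sets of the factors in Proposition \ref{prop:encode}(a) that belong to this block. Let $Z$ be the product over $K$ of the resulting threefolds and $(\PP^1)^n$. Then the zeros and poles of all the $g_l$ on $Z$ lie in a good divisor $E$.

Call a component of $E$ {\it odd} if $g_1$ has odd order along it. If two odd components meet, blow up their intersection. This separates them, the exceptional divisor is not odd, and the reduced preimage of $E$ is good. After finitely many steps, the odd components are disjoint. If $g_1$ is not a square, the normalization of $Z$ in $K(Z)(\sqrt{g_1})$ is now locally given by $y^2=\epsilon$ or $y^2=\epsilon\xi$, where $\epsilon$ is a unit and $\xi$ defines a component of $E$. So it is smooth, and the reduced preimage of $E$ is good. Repeat this for $g_2,\dots,g_R$.
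\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:undecidable}]
We use two known results. Write $m\mid_p m'$ if $m'=p^em$ for some integer $e\ge0$. By Pheidas \cite{Ph1}, no algorithm decides whether a finite system $\Theta$ of conditions
\[
m_i+m_j=m_l,\qquad m_i=1,\qquad m_i\mid_p m_j
\]
has a solution in nonnegative integers $m_1,\dots,m_n$. By Eisentr\"ager \cite{Ei}, the valuation ring of the $t$-adic valuation $\ord$ on $K_\infty$ is Diophantine, since $p>2$.

Given $\Theta$, let $\cA$ be the set of $x\in(K_\infty^*)^n$ such that the rational numbers $m_i=\ord x_i$ are nonnegative and satisfy $\Theta$. Equalities and inequalities between valuations are Diophantine. The condition $m_i\mid_p m_j$ holds if and only if $m_j\ge m_i$ and there exist $u\sim v$ with $\ord u=m_i$ and $\ord v=m_j$. By Lemma \ref{lem:link}(a), we can therefore compute a system that defines $\cA$. Let $U$ be given by Proposition \ref{prop:encode}, and let $U'$ be one of its connected components.

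If $\Theta$ has no solution in nonnegative integers, then $\cA\cap K^n$ is empty, and so is $U'(K)$. If $\Theta$ has such a solution, then $\cA\cap K^n$ is nonempty and $t$-adically open, hence Zariski dense. In that case the $K$-points of some component of $U$ are dense. The sign changes of the $y_l$ permute the components transitively, so $U'(K)$ is dense.

Thus $\Theta$ is solvable if and only if $U'(K)$ is dense. If $U'$ is not geometrically connected, which can be tested, then it has no $K$-point and $\Theta$ is not solvable. Otherwise, a smooth projective model $V$ of $U'$ exists by Lemma \ref{lem:resolve}. We can find one by exhaustive search, since we can test smoothness and test whether two rational maps are mutually inverse. The construction in the proof of Theorem \ref{thm:universal} is also effective. It yields a variety $W$ of general type such that $W(K)$ is dense if and only if $\Theta$ is solvable. An algorithm for density would therefore contradict the theorem of Pheidas.
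\end{proof}

\end{document}
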